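\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{times}

\makeatletter\@addtoreset{equation}{section}\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\def\Chi{\mathcal X}
\def\D{\mathcal D}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\SS{\mathcal S}
\def\eps{\varepsilon}
\def\RR{{\mathbb R}}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Long-time behavior of Riesz aggregation in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the gradient flow of a Riesz energy under a height
constraint carries every density of finite second moment to a ball, in
all dimensions and at an explicit rate. For the Keller--Segel equation
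in dimensions $n=3,4$ with diffusion exponent $m\ge n/2$, we prove that
every solution converges to the ground state up to translations, with no
loss of mass. Both results rest on a new identity, which expresses a
first variation of the interaction energy as the integral of a square.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Let $\rho$ be the density of a population on $\RR^n$ whose members
attract each other through a {\em Riesz potential}
$$
\phi_\lambda(x)=\frac1{c_\lambda}|x|^{-(n-\lambda)}\,,\qquad 1<\lambda<n\,.
$$
The constant is chosen so that $\phi_\lambda$ is the fundamental solution
of $(-\Delta)^{\lambda/2}$, and $\lambda=2$ gives the Newton potential.
The potential and the energy of $\rho$ are
$$
\Phi_\rho=\phi_\lambda*\rho\,,\qquad
\E(\rho)=\iint \rho(x)\rho(y)\phi_\lambda(x-y)\,dxdy\,.
$$
Among densities with
\begin{equation}
\label{eq:class}
0\le\rho\le1\,,\qquad \int\rho\,dx=|B^n|\,,
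\end{equation}
the energy is largest for the characteristic function of the unit ball
$B^n$. This maximum is stable: the {\em deficit} and the {\em asymmetry},
$$
\delta(\rho):=\E(\Chi_{B^n})-\E(\rho)\,,\qquad
\alpha(\rho):=\inf_{z\in\RR^n}\|\rho-\Chi_{z+B^n}\|_{L^1}\,,
$$
satisfy
\begin{equation}
\label{eq:stability}
\delta(\rho)\ge C_\lambda\,\alpha^2(\rho)
\end{equation}
with a constant $C_\lambda>0$ depending on $n$ and $\lambda$. This was
proved for sets by Burchard and Chambers~\cite{BC} and by Fusco and
Pratelli~\cite{FP}, and for all densities in Eq.~\eqref{eq:class} by Frank
and Lieb~\cite{FL}. The inequality describes a population whose energy is
nearly maximal. Does a population that moves so as to increase its energy
ever reach that state? Or can it break into pieces that drift apart?

In this paper, we answer this question for the gradient flow of $-\frac12\E$
in the Wasserstein metric, under the constraint $\rho\le1$. This flow is the
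{\em congested aggregation equation}
\begin{equation}
\label{eq:CA}
\begin{split}
&\partial_t\rho+\Div(\rho u)=0\,,\qquad u=\nabla\Phi_\rho-\nabla p\,,\\
&p\ge0\,,\qquad p\,(1-\rho)=0\,.
\end{split}
\end{equation}
The pressure $p$ enforces the constraint. For characteristic functions,
Eq.~\eqref{eq:CA} is a Hele-Shaw problem driven by self-attraction. By a
{\em solution} we mean a weakly continuous family $(\rho_t)_{t\ge0}$ of
densities satisfying Eq.~\eqref{eq:class}, together with a pressure
$p\in L^2_{\rm loc}([0,\infty);H^1(\RR^n))$, such that Eq.~\eqref{eq:CA}
holds in the sense of distributions. This is the formulation of~\cite{MRS}.
For well-posedness with the Newton potential, see~\cite{Craig,CKY,HLP}.
Our result applies to every solution. We denote the second moment by
$$
J(\rho)=\int|x|^2\rho(x)\,dx\,.
$$

\begin{theorem}[Convergence to the ball]
\label{thm:main}
Let $n\ge2$ and $\lambda\in(1,n)$, and let $(\rho_t)$ be a solution of
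Eq.~\eqref{eq:CA} with $J(\rho_0)<\infty$. Then $J(\rho_t)$ is
nonincreasing, and
$$
\delta(\rho_t)\le C\,t^{-\frac2{n+2-\lambda}}\,,\qquad
\alpha(\rho_t)\le C\,t^{-\frac1{n+2-\lambda}}\qquad(t>0)\,,
$$
where $C$ depends only on $n$, $\lambda$, and $J(\rho_0)$. Moreover,
$\rho_t$ converges in $L^1$ to $\Chi_{x_0+B^n}$, where $x_0$ is the center
of mass of $\rho_0$.
\end{theorem}

No symmetry, regularity, connectedness, or closeness to a ball is assumed.
Other values of the mass are covered by scaling.

Replacing the hard constraint with a nonlinear diffusion gives the
{\em Keller--Segel equation}
\begin{equation}
\label{eq:KS}
\partial_t\rho=\Delta\rho^m-\Div(\rho\nabla\Phi_\rho)\,,\qquad \lambda=2\,,
\end{equation}
which is the gradient flow of the free energy
$$
\F(\rho)=\frac1{m-1}\int\rho^m\,dx-\frac12\E(\rho)\,.
$$
For $n\ge3$ and $m>2-\frac2n$, bounded initial data give rise to a unique
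global weak solution. For each mass there is a unique steady state up to
translation, and it minimizes $\F$. These facts are stated precisely in
Section~\ref{sec:KS}.

\begin{theorem}[Convergence to the ground state]
\label{thm:KS}
Let $n\in\{3,4\}$ and $m\ge\frac n2$. Let $(\rho_t)$ be the solution of
Eq.~\eqref{eq:KS} with nonnegative, nonzero initial data
$\rho_0\in L^1\cap L^\infty$ such that $J(\rho_0)<\infty$, and let
$\rho_\infty$ be the centered steady state of the same mass. Then
$$
\lim_{t\to\infty}\F(\rho_t)=\F(\rho_\infty)\,,\qquad
\lim_{t\to\infty}\ \inf_{z\in\RR^n}\|\rho_t-\rho_\infty(\cdot-z)\|_{L^1}=0\,.
$$
\end{theorem}

In three dimensions this includes the exponents $m=2$ and $m=\frac53$,
familiar from population models and from the theory of polytropic stars.

Both statements were known in the plane, for the logarithmic potential.
Craig, Kim, and Yao~\cite{CKY} proved that patch solutions of
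Eq.~\eqref{eq:CA} converge to a disk, with an energy gap of order
$t^{-1/6}$. Carrillo, Hittmeir, Volzone, and Yao~\cite{CHVY} showed that
steady states of Eq.~\eqref{eq:KS} are radial in every dimension, and
proved convergence for $n=2$ and $m>1$. Both papers leave open the
long-time behavior for $n\ge3$; see also the survey~\cite{CCY}. In those
dimensions, Kim and Yao~\cite{KY} proved convergence for radial solutions
of Eq.~\eqref{eq:KS}. To our knowledge, Theorems~\ref{thm:main}
and~\ref{thm:KS} are the first convergence results for general data in any
dimension $n\ge3$.

The difficulty is compactness. Since the attraction decays with distance,
a family of widely separated clumps is almost stationary, and monotonicity
of the energy cannot exclude that it persists. In the plane, one can use
the second moment, because the logarithmic attraction contributes to its
derivative a constant that depends only on the mass. For a Newtonian patch
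$\rho=\Chi_A$ in dimension $n\ge3$, the derivative is instead
$$
\frac d{dt}J=2n\,T(A)-(n-2)\,\E(\Chi_A)\,,
$$
where $T$ is the torsional rigidity. Symmetrization increases both $T$ and
$\E$, and gives no information on the sign. We show that this expression,
and its analogue for every attractive kernel, is minus the integral of a
square.

The vector field that we use is built from the torsion function. It was
used in the plane by G\'omez-Serrano, Park, Shi, and Yao~\cite{GPSY} to prove
radial symmetry of stationary vortices, both for patches and level by
level. Their sign comes from Talenti's theorem, and so relies on the
logarithmic kernel. Reading the monotonicity of one functional along the
flow of another in both directions is the flow interchange principle
of~\cite{MMS}. The new ingredient here is the identity in
Proposition~\ref{prop:square}. It also shows that Eq.~\eqref{eq:stability}
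implies the sharp quantitative Saint-Venant inequality for $n\ge3$, see
Example~\ref{ex:torsion}.

Theorem~\ref{thm:KS} falls short of a complete description of the
Keller--Segel dynamics in two ways. These are the first two of the
following questions.

\begin{question}
Does Theorem~\ref{thm:KS} hold for all $n\ge3$ and $m>2-\frac2n$?
\end{question}

Our main estimate, Proposition~\ref{prop:virial}, holds in that whole range.
The restrictions on $n$ and $m$ are used once, to integrate a differential
inequality for the second moment.

\begin{question}
Can the translation in Theorem~\ref{thm:KS} be chosen independently of $t$?
\end{question}

It can for even initial data. In general, we do not exclude that a
vanishing amount of mass travels so far that it displaces the rest.

\begin{question}
Does a compactly supported solution of Eq.~\eqref{eq:CA} stay in a fixed
bounded set for all time?
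\end{question}

If it does, then the computation for the toy model in
Section~\ref{sec:outline} shows that it converges exponentially fast.

\section{Outline of the proof}
\label{sec:outline}

Set $\gamma=n+2-\lambda>2$, and write
\begin{equation}
\label{eq:def-g}
\nabla\phi_\lambda(x)=-g_\lambda(|x|^2)\,x\,,\qquad
g_\lambda(s)=\frac{n-\lambda}{c_\lambda}\,s^{-\gamma/2}\,.
\end{equation}
Since $\lambda>1$, both $\phi_\lambda$ and $\nabla\phi_\lambda$ lie in
$L^1+L^\infty$. Thus $\Phi_\rho$ is bounded and Lipschitz continuous
whenever $\rho\in L^1\cap L^\infty$.

We use a standard fact on the continuity equation
$\partial_t\rho+\Div(\rho u)=0$, see~\cite[Chapter 8]{AGS}. If
$J(\rho_0)<\infty$ and $\int\rho|u|^2\,dx$ is locally integrable in time,
then the first and second moments of $\rho_t$ are locally absolutely
continuous, with
\begin{equation}
\label{eq:moments}
\frac d{dt}\int x\rho\,dx=\int\rho u\,dx\,,\qquad
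\frac d{dt}J(\rho)=2\int\rho\,u\cdot x\,dx\,.
\end{equation}

For a measurable set $A$ of finite volume, let
$$
H(A)=\{q\in H^1(\RR^n)\ :\ q=0\ \text{a.e. outside } A\}\,.
$$
By the Faber--Krahn inequality, this is a Hilbert space with the Dirichlet
inner product. The gradient of any $q\in H(A)$ vanishes a.e.\ outside $A$.
The {\em torsion function} $w_A\in H(A)$ is defined by
\begin{equation}
\label{eq:def-w}
\int\nabla w_A\cdot\nabla q\,dx=\int q\,dx\qquad\text{for all } q\in H(A)\,,
\end{equation}
and the torsional rigidity is $T(A)=\int w_A=\int|\nabla w_A|^2$. Testing
with the negative part shows that $w_A\ge0$. If $|A|\le|B^n|$, then the
inequalities of Talenti and Saint-Venant~\cite{T} give
\begin{equation}
\label{eq:Talenti}
w_A\le\frac1{2n}\,,\qquad n^2\,T(A)\le n^2\,T(B^n)=J(\Chi_{B^n})\,.
\end{equation}
Their proofs use only the level sets of $w_A$, and need no regularity of
$A$. By scaling, $w_A$ is bounded for every $A$ of finite volume.

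We call $(\sigma,A)$ an {\em admissible pair} if $0\le\sigma\le1$,
$\int(1+|x|^2)\sigma\,dx<\infty$, and $\sigma=1$ on $A$. The set $A$ may be
empty. To such a pair we attach the vector field
$$
Y_A(x)=x+n\nabla w_A(x)\,,
$$
which lies in $L^2(\sigma\,dx)$ and equals $x$ outside $A$. For
$q\in H(A)$ and $z\in\RR^n$, integration by parts gives
$\int\nabla q\cdot(x-z)=-n\int q$. Therefore
\begin{equation}
\label{eq:div-free}
\int\nabla q\cdot(Y_A-z)\,dx=0\qquad\text{for all } q\in H(A)\,,\ z\in\RR^n\,.
\end{equation}
In other words, $Y_A$ is divergence-free on $A$.

Now let $\rho$ solve Eq.~\eqref{eq:CA}, and take $A=\{\rho=1\}$ and $Y=Y_A$.
The velocity $u$ is divergence-free on $A$ as well, so we may replace $x$
with $Y$ in Eq.~\eqref{eq:moments}. The pressure then drops out by
Eq.~\eqref{eq:div-free}, and we are left with
$\frac d{dt}J(\rho)=-\SS(\rho)$, where
\begin{equation}
\label{eq:def-S}
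\begin{split}
\SS(\rho):=&\ -2\int\rho\,Y\cdot\nabla\Phi_\rho\,dx\\
=&\ \iint g_\lambda(|x-y|^2)\,(x-y)\cdot\bigl(Y(x)-Y(y)\bigr)\,
\rho(x)\rho(y)\,dxdy\,.
\end{split}
\end{equation}
This is the first variation of $\E$ along $-Y$. We seek a lower bound on
$\SS(\rho)$ in terms of the deficit.

\subsection*{The toy model}
Replace $g_\lambda$ with the constant $1$, which corresponds to a quadratic
attraction, and put the center of mass at the origin. Then
$\int\rho Y=0$, and Eq.~\eqref{eq:div-free} with $q=w_A$ yields
\begin{equation}
\label{eq:toy}
\int\rho|Y|^2\,dx=\int\rho\,x\cdot Y\,dx=J(\rho)-n^2T(A)\,.
\end{equation}
It follows from Eq.~\eqref{eq:Talenti} that
$$
\SS(\rho)=\iint|Y(x)-Y(y)|^2\rho(x)\rho(y)\,dxdy
\ \ge\ 2|B^n|\,\bigl(J(\rho)-J(\Chi_{B^n})\bigr)\,.
$$
So in the toy model, the second moment decays exponentially to its minimal
value.

\bigskip
The first equality survives for every kernel, at the price of a weight that
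depends on the torsion function. Lift each point $x$ to the circle
$$
\bigl\{\bigl(x,\sqrt{2nw_A(x)}\,e^{i\theta}\bigr)\ :\ 0\le\theta<2\pi\bigr\}
\subset\RR^{n+2}\,.
$$
We show in Section~\ref{sec:square} that
\begin{equation}
\label{eq:square}
\SS(\rho)=\iint K\,|Y(x)-Y(y)|^2\,\rho(x)\rho(y)\,dxdy\,,
\end{equation}
where $K$ is the mean value of $g_\lambda$ on the squared distances between
the circles over $x$ and $y$. In Section~\ref{sec:coercive}, we deduce
that $\SS$ controls a power of the deficit. Theorem~\ref{thm:main} follows
in Section~\ref{sec:main}. For the Keller--Segel equation, we apply the
identity to all pairs of level sets of $\rho$. This is done in
Section~\ref{sec:layers}, and Theorem~\ref{thm:KS} is proved in
Section~\ref{sec:KS}.

\section{Some test cases}
\label{sec:examples}

Before proving Eq.~\eqref{eq:square}, we look at what it says in some
special cases. The first two show where the square vanishes, and why the
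sign of $\SS$ is not apparent from its definition.

\begin{example}[Ball]
If $A$ is the ball of radius $r$ about $z$, then $2nw_A=r^2-|x-z|^2$ on $A$.
The lifted circles fill out a sphere of radius $r$ in $\RR^{n+2}$. The field
$Y_A$ is constant on $A$, with value $z$, and $\SS(\Chi_A)=0$.
\end{example}

\begin{example}[Ellipsoid]
If $A$ is a centered ellipsoid with semi-axes $r_1,\dots,r_n$, then the
components of $Y_A$ on $A$ are
$$
\Bigl(1-\frac{n\,r_i^{-2}}{\sum_j r_j^{-2}}\Bigr)\,x_i\,.
$$
The field $-Y_A$ shortens the longest axis and stretches the shortest one.
Unless $A$ is a ball, the integrand in Eq.~\eqref{eq:def-S} changes sign.
\end{example}

The next example compares the Coulomb energy with the torsional rigidity.

\begin{example}[Newton potential]
\label{ex:torsion}
Let $n\ge3$ and $\lambda=2$, and let $A$ be bounded. Using the homogeneity of
$\phi_2$ and the equation $-\Delta\Phi_{\Chi_A}=\Chi_A$, we find that
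$$
(n-2)\,\E(\Chi_A)-2n\,T(A)=\SS(\Chi_A)\ge0\,,
$$
with equality for balls. If $|A|=|B^n|$, then Eq.~\eqref{eq:stability} gives
$$
T(B^n)-T(A)\ \ge\ \frac{n-2}{2n}\,\delta(\Chi_A)
\ \ge\ \frac{n-2}{2n}\,C_2\,\alpha^2(\Chi_A)\,.
$$
This recovers, for $n\ge3$, the quadratic stability of the Saint-Venant
inequality due to Brasco, De Philippis, and Velichkov~\cite{BDV}. For another
recent proof, see~\cite{GMR}.
\end{example}

The last example accounts for the exponent in Theorem~\ref{thm:main}.

\begin{example}[Distant mass]
\label{ex:far}
For large $D$, shrink the unit ball so that it loses mass $D^{-2}$, and spread
this mass uniformly over the shell $D<|x|<2D$. The second moment stays
bounded as $D\to\infty$, and the deficit is of order $D^{-2}$. The field $Y$
vanishes on the ball and equals $x$ on the shell. Hence $\SS$ is of order
$D^{-2}D^{\lambda-n}=D^{-\gamma}$, and $\delta$ is comparable to
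$\SS^{2/\gamma}$.
\end{example}

\section{First variation}
\label{sec:square}

In this section, we prove Eq.~\eqref{eq:square} in a bilinear form. Given a
function $g$ on $[0,\infty)$, define for $a,b,s\ge0$
\begin{equation}
\label{eq:def-K}
K(a,b,s)=\frac1{2\pi}\int_0^{2\pi}
g\Bigl(s+\bigl|\sqrt a\,e^{i\theta}-\sqrt b\,\bigr|^2\Bigr)\,d\theta\,.
\end{equation}
This is symmetric in $a$ and $b$. If $g$ is decreasing, then
\begin{equation}
\label{eq:K-lower}
K(a,b,s)\ge g\bigl(s+(\sqrt a+\sqrt b)^2\bigr)\,.
\end{equation}

\begin{prop}[The first variation is a square]
\label{prop:square}
Let $g$ be a $C^1$ function such that $g$ and $g'$ are bounded, or let
$g=g_\lambda$. Given two admissible pairs $(\sigma_1,A_1)$ and
$(\sigma_2,A_2)$, set
$$
a(x)=2nw_{A_1}(x)\,,\quad b(y)=2nw_{A_2}(y)\,,\quad
S(x,y)=Y_{A_1}(x)-Y_{A_2}(y)\,.
$$
Then
\begin{equation}
\label{eq:identity}
\begin{split}
&\iint g(|x-y|^2)\,(x-y)\cdot S(x,y)\ \sigma_1(x)\sigma_2(y)\,dxdy\\
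&\qquad=\iint K\bigl(a(x),b(y),|x-y|^2\bigr)\,|S(x,y)|^2\
\sigma_1(x)\sigma_2(y)\,dxdy\,.
\end{split}
\end{equation}
\end{prop}

For $g=g_\lambda$, the left hand side of Eq.~\eqref{eq:identity} equals
\begin{equation}
\label{eq:lhs}
-\int\sigma_1\,Y_{A_1}\cdot\nabla\Phi_{\sigma_2}\,dx
-\int\sigma_2\,Y_{A_2}\cdot\nabla\Phi_{\sigma_1}\,dy\,.
\end{equation}
We will test Eq.~\eqref{eq:div-free} with a primitive of $K$,
$$
L(a,b,s)=\int_0^aK(a',b,s)\,da'\,.
$$
The proof depends on one relation between $K$ and $L$.

\begin{lem}[Two disks]
\label{lem:disks}
Let $g$ be a $C^1$ function. For all $a,b,s\ge0$,
$$
\partial_sL(a,b,s)+\partial_sL(b,a,s)=K(a,b,s)-g(s)\,.
$$
\end{lem}

\begin{proof}
Fix $\eta\in\RR^2$ with $|\eta|^2=b$. In polar coordinates, we see that
$$
L(a,b,s)=\frac1\pi\int_{\{\xi\in\RR^2:\,|\xi|^2<a\}}
g\bigl(s+|\xi-\eta|^2\bigr)\,d\xi\,.
$$
The planar vector field
$$
G(\zeta)=\frac{g(s+|\zeta|^2)-g(s)}{|\zeta|^2}\,\zeta
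$$
is locally Lipschitz, with $\Div G=2g'(s+|\zeta|^2)$. Write
$\langle\,\cdot\,\rangle$ for the average over all $\xi$ and $\eta$ on the
circles $|\xi|^2=a$ and $|\eta|^2=b$. By the divergence theorem and rotation
invariance,
$$
\partial_sL(a,b,s)=\bigl\langle G(\xi-\eta)\cdot\xi\bigr\rangle\,,\qquad
\partial_sL(b,a,s)=\bigl\langle G(\eta-\xi)\cdot\eta\bigr\rangle\,.
$$
Since $G$ is odd, the sum of the two expressions is
$$
\bigl\langle G(\xi-\eta)\cdot(\xi-\eta)\bigr\rangle
=\bigl\langle g(s+|\xi-\eta|^2)\bigr\rangle-g(s)\,,
$$
as claimed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:square}]
Assume first that $g$ and $g'$ are bounded. Then $K$ is bounded, and
$|L(a,b,s)|+|\partial_sL(a,b,s)|\le Ca$. Abbreviate $s=|x-y|^2$. For fixed
$y$, the function
$$
q(x)=L\bigl(a(x),b(y),|x-y|^2\bigr)
$$
vanishes a.e.\ outside $A_1$, and has gradient
$K\nabla a+2\,\partial_sL(a,b,s)\,(x-y)$. Since $a$ is bounded and $A_1$ has
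finite second moment, $q$ belongs to $H(A_1)$. We apply
Eq.~\eqref{eq:div-free} with $z=Y_{A_2}(y)$, and recall that $\sigma_1=1$ on
$A_1$. For almost every $y$, this gives
$$
\int\Bigl(K\nabla a(x)+2\,\partial_sL(a,b,s)\,(x-y)\Bigr)\cdot S\
\sigma_1(x)\,dx=0\,.
$$
Exchanging the roles of the two pairs, we obtain for almost every $x$
$$
\int\Bigl(K\nabla b(y)-2\,\partial_sL(b,a,s)\,(x-y)\Bigr)\cdot S\
\sigma_2(y)\,dy=0\,.
$$
Integrate the first equation against $\sigma_2$ and the second against
$\sigma_1$, and subtract. All integrals converge absolutely, because
$x-y$, $\nabla a$, and $\nabla b$ are square integrable with respect to
$\sigma_1(x)\sigma_2(y)\,dxdy$. By Lemma~\ref{lem:disks}, the result is
$$
\iint\Bigl(K\,(\nabla a-\nabla b)+2\bigl(K-g(s)\bigr)(x-y)\Bigr)\cdot S\
\sigma_1\sigma_2\,dxdy=0\,.
$$
Since $\nabla a-\nabla b+2(x-y)=2S$, this is Eq.~\eqref{eq:identity}.

For $g=g_\lambda$, apply the first case to $g_\lambda(s+\eps)$ and let
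$\eps\downarrow0$. The right hand side converges by monotone convergence.
On the left, the integrand is dominated by
$$
|\nabla\phi_\lambda(x-y)|\,\bigl(|Y_{A_1}(x)|+|Y_{A_2}(y)|\bigr)\,
\sigma_1(x)\sigma_2(y)\,.
$$
This is integrable, since $|\nabla\phi_\lambda|*\sigma_i$ is bounded and
$\sigma_iY_{A_i}\in L^1$ for $i=1,2$.
\end{proof}

\section{Comparison with the ball}
\label{sec:coercive}

In this section, we bound the deficit by the first variation. The notation
$a\lesssim b$ means here that $a\le Cb$, with $C$ depending only on $n$,
$\lambda$, and the number $J_0$ below.

\begin{prop}[Coercivity]
\label{prop:coercive}
If $\rho$ satisfies Eq.~\eqref{eq:class} and $J(\rho)\le J_0$, then
$$
\delta(\rho)\lesssim\SS(\rho)^{2/\gamma}\,.
$$
\end{prop}

By Example~\ref{ex:far}, the exponent cannot be improved. Throughout the
section, we write $A=\{\rho=1\}$, $w=w_A$, and $Y=Y_A$. The first lemma
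selects a center.

\begin{lem}[Choice of center]
\label{lem:center}
There is a point $z$ with $|z|\lesssim1$ such that
$$
\int\frac{|Y(x)-z|^2}{(1+|x-z|)^\gamma}\,\rho(x)\,dx\lesssim\SS(\rho)\,.
$$
\end{lem}

\begin{proof}
Let $r^2=2J_0/|B^n|$. By Chebyshev's inequality, $rB^n$ carries at least half
of the mass. Let $z$ be the mean of $Y$ with respect to $\rho\,dx$ on $rB^n$.
Eq.~\eqref{eq:toy} holds wherever the center of mass lies, and shows that
$\int\rho|Y|^2\le J_0$. Thus $|z|\le r$. By Eqs.~\eqref{eq:Talenti}
and~\eqref{eq:K-lower}, the weight in Eq.~\eqref{eq:square} satisfies
$$
K\ge g_\lambda(|x-y|^2+4)\gtrsim(1+|x-z|)^{-\gamma}\qquad(|y|\le r)\,.
$$
Restrict the integral in Eq.~\eqref{eq:square} to $|y|\le r$, and apply
Jensen's inequality in $y$.
\end{proof}

The second lemma is a truncated version of the toy model. For $R>1$, let
$Z(x)=x\min\{1,R/|x|\}$ be the projection onto $RB^n$, and set
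$$
I=\int\bigl||Z|^2-1\bigr|\ |\rho-\Chi_{B^n}|\,dx\,.
$$

\begin{lem}[Truncated second moment]
\label{lem:truncate}
Let $R=5n$, and let $\Omega=\{x:|x|>R+1,\ |Y(x)|\ge|x|/2\}$. Then
$$
I\le4\int_{|x|\le R+1}\rho|Y|^2\,dx+4R^2\int_\Omega\rho\,dx\,.
$$
\end{lem}

\begin{proof}
The functions $|Z|^2-1$ and $\rho-\Chi_{B^n}$ have the same sign, and the
second has mean zero. Hence $I=\int\rho|Z|^2-J(\Chi_{B^n})$. Since
$\Div Z\le n$ and $w\ge0$, Eq.~\eqref{eq:Talenti} gives
\begin{equation}
\label{eq:I-upper}
\begin{split}
\int\rho\,|Z+n\nabla w|^2\,dx
&=\int\rho|Z|^2\,dx-2n\int w\Div Z\,dx+n^2T(A)\\
&\ge\int\rho|Z|^2\,dx-n^2T(A)\ \ge\ I\,.
\end{split}
\end{equation}

We estimate the left hand side in terms of $\mu=\int_{|x|>R}\rho\,dx$. For
$|x|\le R+1$,
$$
|Z+n\nabla w|^2\le2|Y|^2+2|x-Z|^2\le2|Y|^2+2\Chi_{\{|x|>R\}}\,.
$$
If $|x|>R+1$ and $x\notin\Omega$, then $n|\nabla w|>R/2$. Thus for all
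$|x|>R+1$,
$$
|Z+n\nabla w|^2\le2R^2+2n^2|\nabla w|^2\le2R^2\Chi_\Omega+10n^2|\nabla w|^2\,.
$$
Test Eq.~\eqref{eq:def-w} with $\eta^2w$, where $\eta=\min\{1,(|x|-R)_+\}$.
Using Young's inequality and $w\le\frac1{2n}\Chi_A$, we find that
$$
\int_{|x|>R+1}|\nabla w|^2\,dx
\le2\int\eta^2w\,dx+4\int w^2|\nabla\eta|^2\,dx\le\mu\,.
$$
Inserting these bounds into Eq.~\eqref{eq:I-upper} yields
$$
I\le2\int_{|x|\le R+1}\rho|Y|^2\,dx+2R^2\int_\Omega\rho\,dx+(2+10n^2)\,\mu\,.
$$
By definition, $I\ge(R^2-1)\mu$. For $R=5n$, the last term is therefore at
most $I/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coercive}]
Both $\delta$ and $\SS$ are invariant under translation. We may thus assume
that $z=0$ in Lemma~\ref{lem:center}, while keeping $J(\rho)\lesssim1$. That
lemma implies
$$
\int_{|x|\le R+1}\rho|Y|^2\,dx\lesssim\SS\,,\qquad
\int_\Omega\rho\,|x|^{2-\gamma}\,dx\lesssim\SS\,.
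$$
By H\"older's inequality,
$$
\int_\Omega\rho\,dx\le
\Bigl(\int_\Omega\rho\,|x|^{2-\gamma}\,dx\Bigr)^{\frac2\gamma}
J(\rho)^{1-\frac2\gamma}\lesssim\SS^{2/\gamma}\,.
$$
Hence $I\lesssim\SS+\SS^{2/\gamma}$ by Lemma~\ref{lem:truncate}.

To bring in the deficit, we expand the energy about the ball, as
in~\cite{BC}. Let $\Phi$ be the potential of $\Chi_{B^n}$, and let $\Phi_1$
be its value on the unit sphere. Since $\phi_\lambda$ is positive definite,
$$
\delta(\rho)=2\int(\Phi-\Phi_1)(\Chi_{B^n}-\rho)\,dx-\E(\Chi_{B^n}-\rho)
\le2\int|\Phi-\Phi_1|\,|\rho-\Chi_{B^n}|\,dx\,.
$$
The function $\Phi$ is bounded and Lipschitz, so that
$|\Phi-\Phi_1|\lesssim\bigl||Z|^2-1\bigr|$. It follows that
$\delta\lesssim I\lesssim\SS+\SS^{2/\gamma}$. This proves the claim when
$\SS\le1$. For $\SS>1$, it holds because $\delta\le\E(\Chi_{B^n})$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:main}

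Let $(\rho,p)$ be a solution, and set $A_t=\{\rho_t=1\}$. For almost every
$t$, we have $p_t\in H(A_t)$, and in particular $\rho\nabla p=\nabla p$.
Since $\nabla\Phi_\rho$ is uniformly bounded, $\int\rho|u|^2$ is locally
integrable in time, and Eq.~\eqref{eq:moments} applies. The center of mass is
conserved, because $\int\nabla p=0$ and $\nabla\phi_\lambda$ is odd.

We first check, by a standard argument (see~\cite{DM}), that for almost
every $t$
\begin{equation}
\label{eq:u-div-free}
\int\nabla q\cdot\rho_tu_t\,dx=0\qquad\text{for all } q\in H(A_t)\,.
\end{equation}
Let $t>0$ be a Lebesgue point of the map $t\mapsto\rho_tu_t\in L^2$. By the
continuity equation, for every $q\in H^1$ the function
$\tau\mapsto\int q\rho_\tau\,dx$ is differentiable at $\tau=t$, with
derivative $\int\nabla q\cdot\rho_tu_t\,dx$. If $q\in H(A_t)$ is nonnegative,
this function is maximal at $\tau=t$, because $\rho_\tau\le1$. So the
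derivative vanishes. A general $q$ is split into its positive and negative
parts.

Let $Y=Y_{A_t}$. We use Eq.~\eqref{eq:u-div-free} with $q=w_{A_t}$, and then
Eq.~\eqref{eq:div-free} with $q=p_t$, to obtain
$$
\frac d{dt}J(\rho_t)=2\int\rho\,u\cdot Y\,dx
=2\int\rho\,\nabla\Phi_\rho\cdot Y\,dx=-\SS(\rho_t)
$$
for almost every $t$. By Proposition~\ref{prop:square}, $\SS\ge0$. Therefore
the second moment is nonincreasing, and
\begin{equation}
\label{eq:S-integrable}
\int_0^\infty\SS(\rho_t)\,dt\le J(\rho_0)\,.
\end{equation}

The energy is locally absolutely continuous, with
$$
\frac d{dt}\E(\rho_t)=2\int\rho\,u\cdot\nabla\Phi_\rho\,dx
=2\int\rho|u|^2\,dx\ge0\,.
$$
The first equality holds when $\phi_\lambda$ is replaced with a radial
mollification. It passes to the limit because the mollified kernels and their
gradients converge in $L^1+L^\infty$. The second is
Eq.~\eqref{eq:u-div-free} with $q=p_t$. Thus the deficit is nonincreasing. By
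Proposition~\ref{prop:coercive} with $J_0=J(\rho_0)$ and
Eq.~\eqref{eq:S-integrable},
$$
t\,\delta(\rho_t)^{\gamma/2}\le\int_0^t\delta(\rho_\tau)^{\gamma/2}\,d\tau
\lesssim\int_0^t\SS(\rho_\tau)\,d\tau\lesssim1\,.
$$
This is the bound on the deficit. The bound on the asymmetry follows from
Eq.~\eqref{eq:stability}.

It remains to locate the limit. Choose $z_t$ such that
$\|\rho_t-\Chi_{z_t+B^n}\|_{L^1}\to0$ as $t\to\infty$. Since $J(\rho_t)$ is
bounded, so is $z_t$ for large $t$. By conservation of the center of mass and
Schwarz' inequality,
$$
|B^n|\,|z_t-x_0|=\Bigl|\int x\,(\Chi_{z_t+B^n}-\rho_t)\,dx\Bigr|
\lesssim\|\rho_t-\Chi_{z_t+B^n}\|_{L^1}^{1/2}\,.
$$
Hence $z_t\to x_0$.
\hfill$\Box$

\section{Decomposition into layers}
\label{sec:layers}

We turn to the Keller--Segel equation. Fix $n\ge3$, $\lambda=2$, and
$m>2-\frac2n$, and set $\beta=(2-m)_+<\frac2n$. In this section, $\rho$ is a
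single nonnegative density with
$$
\int\rho\,dx=M\,,\qquad\rho\le\Lambda\,,\qquad J(\rho)<\infty\,,\qquad
\rho^m\in H^1(\RR^n)\,.
$$
Implied constants now depend only on $n$, $m$, $M$, and $\Lambda\ge1$. The
velocity and the dissipation are defined by
$$
\rho u=\rho\nabla\Phi_\rho-\nabla\rho^m\,,\qquad\D=\int\rho|u|^2\,dx\,,
$$
and we assume that $\D<\infty$. We measure the size of $\rho$ by
$$
R=\bigl(3+J(\rho)\bigr)^{1/2}\,.
$$

\begin{prop}[Virial inequality]
\label{prop:virial}
For each $\eps\in(0,1]$ there is a number $\SS_\eps\ge0$ with the following
two properties. First,
\begin{equation}
\label{eq:virial}
2\int\rho\,u\cdot x\,dx\le-\SS_\eps+2nM\eps^{m-1}
+C\Bigl(\eps^{-\beta}\log\tfrac e\eps\Bigr)^{1/2}\D^{1/2}\,,
\end{equation}
where $C$ depends only on $n,m,M,\Lambda$. Second, for every $\theta>0$ there
are constants $r_\theta$ and $C_\theta$, depending only on
$\theta,n,m,M,\Lambda$, such that
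\begin{equation}
\label{eq:spread}
\iint_{|x-y|>r_\theta}\rho(x)\rho(y)\,dxdy
\le\theta+C_\theta R^{n-2}\SS_\eps\,.
\end{equation}
\end{prop}

Eq.~\eqref{eq:spread} says that $\SS_\eps$ is at least of order $R^{2-n}$,
unless almost all of the mass lies in one clump.

For $h>0$, let $A_h=\{\rho>h\}$, and let $w_h$ and $T_h$ be its torsion
function and its torsional rigidity. The pressure above level $h$,
$$
q_h=\frac m{m-1}\bigl(\rho^{m-1}-h^{m-1}\bigr)_+\,,
$$
belongs to $H(A_h)$, and $u=\nabla\Phi_\rho-\nabla q_h$ on $A_h$. For
$h<h'$, Eq.~\eqref{eq:def-w} gives
$\int|\nabla w_h-\nabla w_{h'}|^2=T_h-T_{h'}$. So $h\mapsto w_h$ is continuous
in $H^1$ outside a countable set, and we may integrate over $h$. We call the
level $h$ {\em wide} if
$$
hT_h\ge2\int q_h\,dx\,,
$$
and {\em narrow} otherwise. In a wide layer, the attraction overwhelms the
pressure. In a narrow layer, the two are balanced up to the dissipation.

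\begin{lem}[One layer]
\label{lem:layer}
If $h$ is wide, then $\int q_h\le\frac12\int w_h\rho$. If $h$ is narrow, then
$h<\Lambda$, $T_h\lesssim h^{-1-\beta}$, and
$$
\int q_h\,dx-\int w_h\rho\,dx\lesssim
h^{-\frac{1+\beta}2}\Bigl(\int_{A_h}|u|^2\,dx\Bigr)^{1/2}\,.
$$
\end{lem}

\begin{proof}
The first claim holds since $\rho>h$ on $A_h$. If $h$ is narrow, then $A_h$
has positive volume, and
$$
hT_h<2\int q_h\,dx\lesssim\int_{A_h}\rho^{m-2}\rho\,dx\lesssim h^{-\beta}\,.
$$
By Eq.~\eqref{eq:def-w} and $-\Delta\Phi_\rho=\rho$,
$$
\int q_h\,dx-\int w_h\rho\,dx
=\int\nabla w_h\cdot(\nabla q_h-\nabla\Phi_\rho)\,dx
=-\int_{A_h}\nabla w_h\cdot u\,dx\,.
$$
Now apply Schwarz' inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:virial}]
We split each layer into two copies of equal weight. Write
$\bar h=\max\{h,\eps\}$, and set
$$
A_{h,1}=A_{\bar h}\,,\qquad
A_{h,2}=\begin{cases}A_{\bar h}\,,&\bar h\text{ narrow},\\
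\emptyset\,,&\bar h\text{ wide}.\end{cases}
$$
The pairs $(\Chi_{A_h},A_{h,i})$ are admissible. Denote their torsion
functions and vector fields by $w_{h,i}$ and $Y_{h,i}$. Let $\nu$ be Lebesgue
measure on the subgraph $\{(x,h):0<h<\rho(x)\}$. Its marginal in $x$ is
$\rho\,dx$. Define
$$
\SS_\eps=\frac14\sum_{i,j=1}^2\iint K\,|Y_{h,i}(x)-Y_{h',j}(y)|^2\,
d\nu(x,h)\,d\nu(y,h')\,,
$$
where $K=K\bigl(2nw_{h,i}(x),2nw_{h',j}(y),|x-y|^2\bigr)$ is given by
Eq.~\eqref{eq:def-K} with $g=g_2$.

{\em Step 1.}\ We prove Eq.~\eqref{eq:virial}. Let
$W=\frac12\int_0^\Lambda(w_{h,1}+w_{h,2})\,dh$, so that
$$
\frac12\sum_{i=1}^2\int_0^\Lambda\Chi_{A_h}Y_{h,i}\,dh=\rho x+n\nabla W\,.
$$
Apply Proposition~\ref{prop:square}, in the form of Eq.~\eqref{eq:lhs}, to each
pair of copies, and integrate over $h$ and $h'$. Fubini's theorem applies
since $|\nabla\phi_2|*\rho$ is bounded, and since $\|\nabla w_{h,i}\|_{L^1}$ is
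bounded uniformly in $h$ for fixed $\eps$. We obtain
$$
\SS_\eps=-2\int(\rho x+n\nabla W)\cdot\nabla\Phi_\rho\,dx
=-2\int\rho\,x\cdot\nabla\Phi_\rho\,dx-2n\int W\rho\,dx\,.
$$
Since $-\int x\cdot\nabla\rho^m=n\int\rho^m$, it follows that
$$
2\int\rho\,u\cdot x\,dx=-\SS_\eps+2n\int\bigl(\rho^m-W\rho\bigr)\,dx\,.
$$
Direct integration shows that
$\rho^m=\min\{\rho,\eps\}^m+\int_0^\Lambda q_{\bar h}\,dh$. Therefore
$$
\int\bigl(\rho^m-W\rho\bigr)\,dx\le M\eps^{m-1}
+\int_0^\Lambda\int\Bigl(q_{\bar h}-\tfrac12(w_{h,1}+w_{h,2})\,\rho\Bigr)\,dxdh\,.
$$
By Lemma~\ref{lem:layer}, the inner integral is nonpositive when $\bar h$ is
wide. By the same lemma and Schwarz' inequality, the narrow levels contribute
at most a constant multiple of
$$
\Bigl(\int_0^\Lambda\bar h^{-1-\beta}\,dh\Bigr)^{1/2}
\Bigl(\int_0^\Lambda\int_{A_h}|u|^2\,dxdh\Bigr)^{1/2}
\lesssim\Bigl(\eps^{-\beta}\log\tfrac e\eps\Bigr)^{1/2}\D^{1/2}\,.
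$$
This proves Eq.~\eqref{eq:virial}.

{\em Step 2.}\ For Eq.~\eqref{eq:spread}, we keep only the term $i=j=2$ in
$\SS_\eps$. Define a length $\ell(x,h)\ge0$ by
$$
\ell^2=2nw_{h,2}+n^2|\nabla w_{h,2}|^2\,.
$$
It vanishes when $\bar h$ is wide, so Lemma~\ref{lem:layer} gives
$\int\ell(x,h)^2\,dx\lesssim h^{-1-\beta}$ for every $h$. Fix $\kappa$ with
$\frac\beta2<\kappa<\frac1n$. Then
\begin{equation}
\label{eq:ell}
\int(h^\kappa\ell)^2\,d\nu\lesssim\int_0^\Lambda h^{2\kappa-\beta-1}\,dh\lesssim1\,.
\end{equation}

Let $k,r\ge1$. We sort the pairs of points $(x,h)$, $(y,h')$ with $|x-y|>r$
into four classes, and bound the measure of each class under $\nu\otimes\nu$.

The first class consists of the pairs with $|x-y|>kR$. Its measure is
$\lesssim k^{-2}$, by Chebyshev's inequality. The second consists of those
with $\ell(x,h)>kh^{-\kappa}$ or $\ell(y,h')>k(h')^{-\kappa}$. Its measure is
$\lesssim k^{-2}$, by Eq.~\eqref{eq:ell}.

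The third class consists of the pairs with
$r<|x-y|\le4k\max\{h^{-\kappa},(h')^{-\kappa}\}$. By symmetry, its measure is at
most
$$
2M\,|B^n|\int_0^{(4k/r)^{1/\kappa}}(4kh^{-\kappa})^n\,dh\,.
$$
For fixed $k$, this tends to zero as $r\to\infty$, because $n\kappa<1$.

For the remaining pairs, $|x-y|\le kR$, and both $\ell(x,h)$ and $\ell(y,h')$
are at most $|x-y|/4$. Hence $|Y_{h,2}(x)-Y_{h',2}(y)|\ge|x-y|/2$, and
$K\ge g_2(\frac54|x-y|^2)$ by Eq.~\eqref{eq:K-lower}. On these pairs, the
integrand of $\SS_\eps$ is $\gtrsim|x-y|^{2-n}\ge(kR)^{2-n}$. So their measure
is $\lesssim(kR)^{n-2}\SS_\eps$.

To obtain Eq.~\eqref{eq:spread}, choose first $k$ and then $r=r_\theta$ so
large that the first three classes together have measure at most $\theta$.
\end{proof}

\section{Proof of Theorem~\ref{thm:KS}}
\label{sec:KS}

We use three known facts, valid for $n\ge3$ and $m>2-\frac2n$.

\begin{itemize}
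\item[(F1)] For initial data as in Theorem~\ref{thm:KS}, Eq.~\eqref{eq:KS} has
a unique global weak solution. It conserves mass and is bounded on
$[0,\infty)\times\RR^n$. It satisfies
$\rho^m\in L^2_{\rm loc}([0,\infty);H^1)$ and
$$
\F(\rho_t)+\int_s^t\D(\tau)\,d\tau\le\F(\rho_s)\qquad(0\le s\le t)\,.
$$
See~\cite{S,BRB,KY}.

\item[(F2)] Up to translation, there is exactly one nonnegative
$\rho\in L^1\cap L^\infty$ of mass $M$ with $\rho^m\in H^1_{\rm loc}$ and
$\nabla\rho^m=\rho\nabla\Phi_\rho$. This is the steady state $\rho_\infty$, and
it is the unique minimizer of $\F$ at mass $M$, up to translation.
See~\cite{CHVY} for radial symmetry, and~\cite{LY,KY} for uniqueness among
radial functions.

\item[(F3)] Every minimizing sequence for $\F$ at mass $M$ has a subsequence
that converges in $L^1$ to a minimizer, after suitable
translations~\cite[Section II]{L}.
\end{itemize}

By (F1) and (F2), $\int_0^\infty\D\,dt<\infty$. Call a time $t$ {\em regular} if
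$\rho_t^m\in H^1$, $\D(t)<\infty$, and Eq.~\eqref{eq:moments} holds at $t$.
Almost every time is regular. At regular times, Proposition~\ref{prop:virial}
applies with constants independent of $t$.

We claim that there are regular times $t_j$ and points $z_j$ such that
\begin{equation}
\label{eq:claim}
\D(t_j)\to0\,,\qquad\text{and the densities } \rho_j=\rho_{t_j}(\cdot+z_j)
\text{ are tight}.
\end{equation}
Given $c\in(0,1]$ and a regular time $t$, we choose $\eps$ in
Proposition~\ref{prop:virial} by
$$
\eps^{m-1}=c\,R(t)^{2-n}\,.
$$
There are two cases.

{\em Case 1.}\ Suppose that for every $c$ there is a regular time at which
$\D<c$ and $R^{n-2}\SS_\eps<4nMc$. Let $t_j$ be such a time for $c=1/j$. By
Eq.~\eqref{eq:spread},
$$
\lim_{r\to\infty}\ \limsup_{j\to\infty}
\iint_{|x-y|>r}\rho_{t_j}(x)\rho_{t_j}(y)\,dxdy=0\,.
$$
In particular, there are a radius $r_0$ and points $z_j$ such that the ball
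$z_j+r_0B^n$ carries mass at least $M/2$ for all large $j$. The mass outside
$z_j+(r_0+r)B^n$ is then at most $2/M$ times the double integral above. This
gives Eq.~\eqref{eq:claim}.

{\em Case 2.}\ Otherwise, there is a $c>0$ such that at every regular time
either $\D\ge c$ or $\SS_\eps\ge4nMc\,R^{2-n}$. In what follows, constants may
depend on $c$. If $\D\ge c$, then
$$
\frac d{dt}R^2\le2R\,\D^{1/2}\le CR\,\D
$$
by Schwarz' inequality. If the other alternative holds, then
Eq.~\eqref{eq:virial} and Young's inequality give
$$
\frac d{dt}R^2\le-2nMc\,R^{2-n}
+C\Bigl(\eps^{-\beta}\log\tfrac e\eps\Bigr)^{1/2}\D^{1/2}
\le CR^{n-2}\eps^{-\beta}\log\tfrac e\eps\ \D\,.
$$
Here we use the hypotheses on $n$ and $m$. For $n=3$ and $m\ge\frac32$, we have
$\beta\le m-1$, and hence $\eps^{-\beta}\le CR$. For $n=4$ and $m\ge2$, we have
$\beta=0$. Either way, $R^{n-2}\eps^{-\beta}\le CR^2$, while
$\log\frac e\eps\le C\log R^2$. Thus at every regular time,
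$$
\frac d{dt}\log\log R^2\le C\,\D\,.
$$
Since $\D$ is integrable, the second moment stays bounded. So
Eq.~\eqref{eq:claim} holds with $z_j=0$, along any regular times with
$\D(t_j)\to0$.

It remains to identify the limit. The functions
$\nabla\rho_j^m=\rho_j\nabla\Phi_{\rho_j}-\rho_ju_j$ are bounded in $L^2$. By
Rellich's theorem, tightness, and the uniform bound in (F1), a subsequence of
$\rho_j$ converges in $L^1$ to a bounded density $\rho_*$ of mass $M$. Then
$\nabla\Phi_{\rho_j}\to\nabla\Phi_{\rho_*}$ uniformly, and $\rho_ju_j\to0$ in
$L^2$. Hence $\nabla\rho_*^m=\rho_*\nabla\Phi_{\rho_*}$, and $\rho_*$ is a
translate of $\rho_\infty$ by (F2).

Along this subsequence, $\F(\rho_{t_j})\to\F(\rho_\infty)$. Since $\F(\rho_t)$
is nonincreasing and $\F(\rho_\infty)$ is the minimal value, we conclude that
$\F(\rho_t)\to\F(\rho_\infty)$ as $t\to\infty$. Every sequence of times tending
to infinity therefore yields a minimizing sequence, and the convergence in
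$L^1$ follows from (F3) and (F2).
\hfill$\Box$

\end{document}
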